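\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Graph}{Gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

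\title[Weierstrass graphs with arbitrary real base]{On the Assouad dimension of Weierstrass graphs with arbitrary real base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the graph of the Weierstrass function $W_{a,b}$ has Assouad dimension $2+\log_b a$ for every $a\in(0,1)$ and every real $b>1/a$. In particular, its Assouad spectrum is constant. This answers a question of Fraser for all Weierstrass functions. The result allows arbitrary phases, and follows from a sharp covering estimate for level sets which is uniform in the height, the location and the scale. The proof uses Hochman's inverse theorem to show that a level set which is too large forces a difference $f(\cdot+t)-f$ to have a large level set as well. Arithmetic properties of the base then let us choose translations for which this is impossible.
\end{abstract}

\maketitle

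\section{Introduction}

The H\"older exponent of a function controls the box dimension of its graph. It says much less about the {\bf Assouad dimension} $\dim_A$, which is governed by the most crowded part of the graph at any pair of scales. To bound the latter one must show that the function never returns to the same height unusually often, and this is difficult even for the most classical examples.

For $0<a<1$ and real $b>1/a$, the Weierstrass function
$$
W_{a,b}(x):=\sum_{k=0}^\infty a^k\cos(b^kx),\qquad 0\le x\le1,
$$
is H\"older continuous with exponent $\alpha=-\log_ba$, and its graph has box dimension $2-\alpha$ \cite{KMY}. Shen \cite{Shen}, following Bara\'nski, B\'ar\'any and Romanowska \cite{BBR}, proved that the Hausdorff dimension has the same value when $b$ is an integer. Ren and Shen \cite{RS} replaced the cosine by any real analytic periodic function for which the sum is not analytic. The restriction to integer bases was recently removed by Iuzhakov for the cosine (see the account in \cite{Liu}) and by Liu \cite{Liu} in the analytic setting.

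Fraser \cite[Question 17.11.1]{Fraser} asked for the Assouad dimension, the quasi-Assouad dimension $\dim_{qA}$ and the {\bf Assouad spectrum} $\dim_A^\theta$ of the Weierstrass and Takagi graphs. Several results suggested values above $2-\alpha$. Yu \cite{Yu} found Takagi graphs whose Assouad dimension exceeds their box dimension. The Assouad dimension equals $2$ for Brownian graphs \cite{HY}, for typical graphs in the little H\"older spaces \cite{FF}, and for many Weierstrass-type series with rapidly growing frequencies \cite{XL}. Chrontsios-Garitsis and Tyson \cite{CT} proved the bound $(2-\alpha-\theta)/(1-\theta)$ for the spectrum of any $\alpha$-H\"older graph, showed that it is attained by a suitably folded Weierstrass graph, and asked whether $W_{a,b}$ itself can attain it. In the other direction, Chrontsios-Garitsis \cite{C} proved that $\dim_A\Graph(W_{a,b})<2$ when $b$ is an integer. We know of no bound below $2$ in the literature for any other base.

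We answer Fraser's question for every Weierstrass function.

\begin{theorem}\label{th:main}
Let $0<a<1$ and let $b>1/a$ be real. Then, for all $\theta\in(0,1)$,
$$
\dim_A\Graph(W_{a,b})=\dim_{qA}\Graph(W_{a,b})=\dim_A^\theta\Graph(W_{a,b})=2+\log_ba.
$$
\end{theorem}

In particular, both questions in \cite[Section 3]{CT} have a negative answer for Weierstrass functions.

Neither the phases nor the exact amplitudes play any role. Write $e(x)=e^{2\pi ix}$, fix $b>1$, $0<\alpha<1$ and $A\ge1$, and consider any series
\begin{equation}\label{eq:f}
f(x)=\sum_{k=0}^\infty\re\bigl(c_k\,e(b^kx)\bigr),\qquad c_k\in\C,\quad A^{-1}\le|c_k|\,b^{\alpha k}\le A.
\end{equation}
Let $N(F,r)$ be the least number of sets of diameter at most $r$ that cover $F$. Our main estimate is the following.

\begin{theorem}\label{th:level}
Let $f$ be as in \eqref{eq:f}. For every $\eps>0$ there is $C>0$ such that
\begin{equation}\label{eq:level}
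N\bigl(\{x\in J:|f(x)-y|\le r^\alpha\},r\bigr)\le C\left(\frac{|J|}{r}\right)^{1-\alpha+\eps}
\end{equation}
for every $y\in\R$, every interval $J$ and all $0<r\le|J|\le1$.
\end{theorem}

The exponent $1-\alpha$ cannot be lowered, since $J$ is covered by $O((|J|/r)^\alpha)$ sets of the form appearing in \eqref{eq:level}.

\begin{corollary}\label{cor:main}
Let $f$ be as in \eqref{eq:f} and let $I$ be a compact interval of positive length.
\begin{itemize}
\item[(i)] The graph of $f$ over $I$ has Hausdorff and Assouad dimension $2-\alpha$.
\item[(ii)] If $g:I\to\R$ is H\"older continuous with exponent greater than $\alpha$, then $\dim_A\{x\in I:f(x)=g(x)\}\le1-\alpha$. In particular, every line meets the graph in a set of Assouad dimension at most $1-\alpha$.
\item[(iii)] For every $\eps>0$ there is $C>0$ such that $\{x\in I:|f(x)-y|\le r\}$ has Lebesgue measure at most $Cr^{1-\eps}$ for all $y\in\R$ and $0<r\le1$.
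\end{itemize}
\end{corollary}

The Hausdorff dimension of $\Graph(W_{a,b})$ is thus recovered, without using any of the results above. For level sets, the bound $1-\alpha$ was obtained by Buczolich, K\"aenm\"aki and Maga \cite{BKM} for the upper box dimension, with the cosine replaced by a prevalent Lipschitz function. The passage between slices and the Assouad dimension of a graph appears in the work of Anttila, B\'ar\'any and K\"aenm\"aki \cite{ABK} on the Takagi function, and in \cite{C}.

\medskip

We describe the proof. When $b$ is an integer, a translation by $b^{-j}$ leaves all high frequencies of $f$ unchanged, so the corresponding difference of $f$ is smooth. This fact is basic in \cite{RS} and \cite{C}, and it has no counterpart for a general base. The Hausdorff dimension can be reached through the equidistribution of the phases $b^kx$ at almost every $x$, as in \cite{Liu}, but that gives no information on an individual level set.

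We argue by contradiction, and extract the translations from the large level sets themselves. If \eqref{eq:level} fails, we choose a random point $X$ which nearly maximizes a combination of its entropy and its entropy given $f(X)$. This is a variational form of the $L^q$ norm of the occupation measure; the use of $L^q$ norms to control all fibers of a map follows Shmerkin \cite{Shmerkin}. We then resample $X$, keeping its high-frequency phases almost fixed, and obtain a second point $X+t$. Proposition \ref{prop:double} shows that $f$ and $f(\cdot+t)$ have essentially the same large level sets near $X$. It rests on Hochman's inverse theorem \cite{Hochman}, which was applied to self-affine sets in \cite{BHR} and to Weierstrass graphs in \cite{RS}.

It remains to choose $t$ so that a difference of $f$ has a gap in its spectrum, since such a function has only thin level sets. For transcendental $b$, Gelfond's criterion shows that the phases of $X$ carry enough entropy for us to prescribe the distance from $b^kt$ to $\Z$ for many $k$. For algebraic $b$, a linear recurrence forces this distance to decay exponentially, and we create the gap by combining many translations. Resampling with a fixed future, and the division of cases according to the arithmetic of $b$, also occur in \cite{Liu}, where the phases have Haar distribution.

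Section \ref{sec:background} fixes notation and states the theorems of Hochman and Gelfond. Section \ref{sec:entropy} contains the part of the argument which is common to all bases. Theorem \ref{th:level} is proved for transcendental bases in Section \ref{sec:trans} and for algebraic bases in Section \ref{sec:alg}. In Section \ref{sec:graphs} we deduce Corollary \ref{cor:main} and Theorem \ref{th:main}.

\section{Background}\label{sec:background}

The function $f$ in \eqref{eq:f} is fixed throughout. It is $\alpha$-H\"older on $\R$. Constants implicit in $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $b$, $\alpha$, $A$ and any subscripts. {\bf Logarithms and entropies are taken to base $b$.} We write $\osc(g,F)=\sup_{x,y\in F}|g(x)-g(y)|$ and $\Delta_tg(x)=g(x+t)-g(x)$. The distance from $x$ to $\Z$ is $\|x\|$, and $4\|x\|\le|e(x)-1|\le2\pi\|x\|$. Thus
\begin{equation}\label{eq:coeff}
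\Delta_tf(x)=\sum_{k\ge0}\re\bigl(g_k\,e(b^kx)\bigr),\qquad|g_k|\asymp b^{-\alpha k}\|b^kt\|.
\end{equation}

The Assouad dimension of a bounded set $F$ is the infimum of those $s$ for which there is $C$ with $N(F\cap B(z,R),r)\le C(R/r)^s$ whenever $z\in F$ and $0<r<R<1$. The Assouad spectrum $\dim_A^\theta F$ of Fraser and Yu \cite{FY} is defined in the same way, under the constraint $r=R^{1/\theta}$. Its limit as $\theta\to1$ is $\dim_{qA}F$, and
\begin{equation}\label{eq:chain}
\dim_HF\le\overline{\dim}_BF\le\dim_A^\theta F\le\dim_{qA}F\le\dim_AF;
\end{equation}
see \cite[Chapter 3]{Fraser}.

For real $s\ge0$, let $h_s$ be the power of $2$ with $b^{-s}/2<h_s\le b^{-s}$, and let $\cD_s$ be the partition of $\R$ into half-open dyadic intervals of length $h_s$. These partitions are nested. All our random variables take finitely many values. If $X$ is real valued, then $X_s$ is the left endpoint of the interval of $\cD_s$ containing $X$. Entropy and mutual information are denoted by $H$ and $\cI$. We use the chain rule freely, as well as the fact that if $V$ determines $V'$ up to $C$ choices, then $H(\,\cdot\,|V,V')\ge H(\,\cdot\,|V)-\log C$.

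For a probability measure $\mu$ on $\R$, let $H_\ell(\mu)$ be its entropy with respect to the dyadic intervals of length $2^{-\ell}$, divided by $\ell\log2$. A dyadic interval $Q$ of positive measure is \emph{$(\eta,m)$-uniform} for $\mu$ if $H_m(\mu^Q)>1-\eta$, and \emph{$(\eta,m)$-atomic} if $H_m(\mu^Q)<\eta$. Here $\mu^Q$ is the normalized restriction of $\mu$ to $Q$, rescaled to $[0,1)$.

\begin{theorem}[Hochman {\cite[Theorem 2.7]{Hochman}}]\label{th:hochman}
For every $\eta>0$ and integer $m\ge1$ there is $\sigma>0$ such that the following holds for all large $\ell$. If $\mu,\nu$ are probability measures on $[0,1]$ and $H_\ell(\mu*\nu)<H_\ell(\mu)+\sigma$, then there are disjoint sets $I,J\subset\{1,\dots,\ell\}$ with $\#(I\cup J)>(1-\eta)\ell$ and the following properties. For $i\in I$, the intervals of length $2^{-i}$ which are $(\eta,m)$-uniform for $\mu$ have total $\mu$-measure greater than $1-\eta$. For $i\in J$, those which are $(\eta,m)$-atomic for $\nu$ have total $\nu$-measure greater than $1-\eta$.
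\end{theorem}

Let $\cU(\mu)$ be the average, over $1\le i\le\ell$, of the total $\mu$-measure of the $(\eta,m)$-uniform intervals of length $2^{-i}$. By the chain rule, $H_\ell(\nu)$ is the average of $H_m(\nu^Q)$ over the same range of lengths, up to $O(m/\ell)$. For $\eta\le1/2$ the conclusion of Theorem \ref{th:hochman} therefore gives
\begin{equation}\label{eq:hochman}
H_\ell(\nu)\le2\,\cU(\mu)+3\eta+O(m/\ell).
\end{equation}

\begin{theorem}[Gelfond \cite{Gelfond}; see {\cite[Theorem 11]{Wald}}]\label{th:gelfond}
There is an absolute constant $C_0$ with the following property. Let $z\in\C$. Suppose that for every large integer $N$ there is a nonzero $Q\in\Z[x]$, of degree at most $N$ and with coefficients of modulus at most $e^N$, such that $|Q(z)|\le e^{-C_0N^2}$. Then $z$ is algebraic.
\end{theorem}

\section{Entropy of large level sets}\label{sec:entropy}

From here to the end of Section \ref{sec:alg} we assume that \eqref{eq:level} fails for some $\eps=\eps_*>0$. We fix $\beta\in(0,1)$ with $\alpha(1-\beta)<\eps_*$.

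\subsection{Extremal pairs}

\begin{definition}
Let $X$ and $Z$ be random variables, with $X$ real valued. The \emph{fibers} of $(X,Z)$ are the supports of the conditional laws of $X$ given $Z$. We call $(X,Z)$ a \emph{pair of level $s$} if $\osc(f,F)\le b^{-\alpha s}$ for every fiber $F$. For $0\le s\le s'$ we put
$$
\Psi_{s,s'}(X,Z):=(1-\beta)H(X_{s'}|X_s)+\beta H(X_{s'}|X_s,Z).
$$
\end{definition}

A pair of level $s$ is a pair of every smaller level. Also $\Psi_{s,s''}=\Psi_{s,s'}+\Psi_{s',s''}$ and $\Psi_{s,s'}\le H(X_{s'}|X_s)\le s'-s+\log2$. For real $n\ge0$, let $P_n$ be the supremum of $\Psi_{s,s+n}$ over all $s\ge0$ and all pairs of level $s+n$. Then $P_n$ is subadditive, so
$$
P:=\lim_{n\to\infty}\frac{P_n}n=\inf_{n>0}\frac{P_n}n,\qquad\cE(n):=\sup_{0\le l\le n}(P_l-Pl)=o(n).
$$
For any real random variable $V$, the pair $(V,f(V)_{\alpha s'})$ has level $s'$. Hence
\begin{equation}\label{eq:basic}
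H(V_{s'}|V_s)-\beta H(f(V)_{\alpha s'}|V_s)\le P_{s'-s}.
\end{equation}

Since \eqref{eq:level} fails, there are arbitrarily large $n$, numbers $s\ge0$, and sets $F$ with $\osc(f,F)\le b^{-\alpha(s+n)}$ which lie in one interval of $\cD_s$ and meet at least $b^{(1-\alpha+\eps_*)n}$ intervals of $\cD_{s+n}$. Take one point of $F$ from each of these intervals, let $X$ be uniform on these points, and let $Z$ be constant. This shows that $P\ge1-\alpha+\eps_*$, so
\begin{equation}\label{eq:P}
P>1-\alpha\beta>1-\alpha.
\end{equation}
We set $\omega:=\beta(1-\alpha)/2$, so that $1-\beta<P-2\omega$.

\begin{definition}
A pair of level $s+n$ is \emph{$\delta$-extremal on $[s,s+n]$} if $\Psi_{s,s+n}\ge(P-\delta)n$. A pair is \emph{thin on $[k,k+L]$} if, inside each interval of $\cD_k$, every fiber meets at most $b^{(1-\alpha)L/4}$ intervals of $\cD_{k+L}$.
\end{definition}

As $P_n\ge Pn$, for all $\delta,n>0$ there is a $\delta$-extremal pair on some interval of length $n$. On the other hand, if $L$ is large, a pair which is thin on $[k,k+L]$ satisfies
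\begin{equation}\label{eq:thin}
\Psi_{k,k+L}\le(1-\beta)(L+\log2)+\omega L/2\le(P-\omega)L.
\end{equation}
The next lemma shows that this is rare for an extremal pair.

\begin{lemma}\label{lem:local}
Let $(X,Z)$ be $\delta$-extremal on an interval of length $n$, and let $[i,i']$ be a subinterval.
\begin{itemize}
\item[(a)] $\Psi_{i,i'}\ge P(i'-i)-\delta n-2\cE(n)$.
\item[(b)] Let $L\ge1$ be an integer and $\eta>0$. The number of integers $k$ with $[k,k+L]\subset[i,i']$ and $\Psi_{k,k+L}\le(P-\eta)L$ is at most
$$
\eta^{-1}\bigl(\delta n+2\cE(n)+(i'-i)\cE(L)/L\bigr).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the additivity of $\Psi$, on bounding the two remaining pieces by the definition of $\cE$. For (b), fix a residue class modulo $L$, and suppose that it contains $q$ of the integers being counted. Split the whole interval into the blocks $[k,k+L]\subset[i,i']$ with $k$ in this class, and at most two further pieces. Then
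$$
(P-\delta)n\le Pn+2\cE(n)+(i'-i)\cE(L)/L-q\eta L.
$$
Now sum over the $L$ classes.
\end{proof}

\subsection{Series with a spectral gap}

Thinness will always come from the following sublevel set estimate of van der Corput type.

\begin{lemma}\label{lem:gap}
Let $g(x)=\sum_{i\ge0}\re(g_i\,e(b^ix))$ with $\sum|g_i|<\infty$. Let $0\le k\le k_1$, $p\ge2$ and $L\ge1$ be integers, and let $F\subset\R$. Suppose that $g_k\ne0$ and
\begin{gather}
\sum_{i\le k_1,\ i\ne k}|g_i|\,b^{q(i-k)}\le|g_k|/4\qquad\text{for }q=p,\ p+1,\label{eq:gap1}\\
\osc(g,F)+\sum_{i>k_1}|g_i|\le|g_k|\,b^{-(p+1)L}.\label{eq:gap2}
\end{gather}
Then the part of $F$ in any interval of length $b^{-k}$ meets $O(p)$ intervals of $\cD_{k+L}$.
\end{lemma}

\begin{proof}
Put $G(v)=\sum_{i\le k_1}\re(g_i\,e(b^{i-k}v))$. By \eqref{eq:gap2} there is $y$ with $|G-y|\le|g_k|b^{-(p+1)L}$ on $b^kF$. Let $J$ be an interval of length $1/16$. Either the real or the imaginary part of $g_ke(v)$ has modulus at least $|g_k|/2$ throughout $J$. By \eqref{eq:gap1}, we get $|G^{(q)}|\ge(2\pi)^q|g_k|/4$ on $J$ for some $q\in\{p,p+1\}$.

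Suppose that $J\cap b^kF$ contains $q+1$ points at mutual distances at least $b^{-L}$. Taking the divided difference of $G-y$ at these points, we find $v\in J$ with
$$
|G^{(q)}(v)|\le\sum_{l=0}^q\frac{q!\,b^{qL}}{l!\,(q-l)!}\,|g_k|\,b^{-(p+1)L}\le2^q|g_k|.
$$
This is impossible, as $\pi^q>4$. So $J\cap b^kF$ is covered by $p+1$ intervals of length $2b^{-L}$.
\end{proof}

\subsection{Doubling an extremal pair}\label{subsec:double}

Let $j\ge0$ and $n\ge1$ be integers and let $(X,Z)$ be a pair of level $j+n$. Let $w$ be uniform on $h_{j+n}\Z\cap[0,h_j)$ and independent of $(X,Z)$. Put
$$
x:=X_{j+n},\qquad u:=x-w.
$$
Thus $[u,u+h_j)$ is a randomly placed window around $X$, and $w$ is the position of $X$ in it. An \emph{$\eps$-label} is a function $S=S(u)$ such that
\begin{equation}\label{eq:label}
\|b^kt\|\le\eps\qquad(k\in\Z,\ j\le k\le j+n)
\end{equation}
whenever $t$ is the difference of two values of $u$ with the same label.

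Given such an $S$, let $(X',Z')$ be a conditionally independent copy of $(X,Z)$ given $(S,w)$. Put
$$
x':=X'_{j+n},\qquad u':=x'-w,\qquad t:=u'-u=x'-x,\qquad U:=(u,u').
$$
Then $(X',Z',w)$ has the same law as $(X,Z,w)$, and $S(u')=S(u)$. For each value of $U$, the \emph{doubled pair} is $(X,(Z,Z'))$ conditioned on this value. Every fiber $\widetilde F$ of a doubled pair has the following property:
\begin{equation}\label{eq:fibers}
\begin{gathered}
\text{$\widetilde F$ has diameter at most $b^{-j}$ and lies in a fiber of $(X,Z)$, and}\\
\text{$\widetilde F+t$ lies within distance $b^{-j-n}$ of a fiber of $(X,Z)$.}
\end{gathered}
\end{equation}
In particular, doubled pairs have level $j+n$, and
\begin{equation}\label{eq:oscdiff}
\osc(\Delta_tf,\widetilde F)\lesssim b^{-\alpha(j+n)}.
\end{equation}

One would expect the second constraint in \eqref{eq:fibers} to make the fibers much smaller. Under the assumption \eqref{eq:P} it does not.

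\begin{proposition}\label{prop:double}
For every $\delta>0$ there are $\eps>0$ and $n_0$ with the following property. If $n\ge n_0$, $(X,Z)$ is $\eps$-extremal on $[j,j+n]$ and $S$ is an $\eps$-label, then with probability at least $1-\delta$ the doubled pair is $\delta$-extremal on $[j,j+n]$.
\end{proposition}

\begin{proof}
Consider any sequence of such data with $\eps\to0$ and $n\to\infty$. It suffices to prove that
\begin{equation}\label{eq:goal}
(1-\beta)H(w|U)+\beta H(w|U,Z,Z')\ge Pn-o(n).
\end{equation}
Indeed, the left side is within $O(1)$ of the mean of $\Psi_{j,j+n}$ over the doubled pairs. Each of these has $\Psi_{j,j+n}\le Pn+\cE(n)$, so Markov's inequality applies.

Choose integers $L\to\infty$ so slowly that $L=o(n)$ and $\eps b^L\le1$. A \emph{block} is an interval $[i,i+L]\subset[j,j+n]$, $i\in j+L\Z$, at distance at least $L/(1-\alpha)$ from both $j$ and $j+n$. Sums over $i$ run over the blocks. The blocks cover $[j,j+n]$ up to length $o(n)$, and an error $O(1)$ in each block contributes $o(n)$. If $t$ satisfies \eqref{eq:label} and $J$ is an interval of length $b^{-i}$, then \eqref{eq:coeff} gives
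\begin{equation}\label{eq:close}
\osc(\Delta_tf,J)\lesssim b^{-\alpha i}\bigl(\eps+b^{-(1-\alpha)(i-j)}+b^{-\alpha(j+n-i)}\bigr)\lesssim b^{-\alpha(i+L)}.
\end{equation}

\emph{Step 1: given the label, $u$ carries little information on $w$.} Given $X_j$, the variable $u$ takes at most twice as many values as $w$. So $\cI(x;u|X_j)$ and $\cI(x;u|X_j,Z)$ are at most $\log2$, and extremality gives
\begin{equation}\label{eq:u}
(1-\beta)H(w|u)+\beta H(w|u,Z)\ge Pn-o(n).
\end{equation}
For each value of $S$ fix a value $u_S$ of $u$ with that label, and put $V=u_S+w$. Then $f(V)=f(x)+\Delta_{u_S-u}f(x)$. By \eqref{eq:close}, $(u,w_i,Z)$ determines $f(V)_{\alpha(i+L)}$ up to $O(1)$ choices. Given $S$, the variables $V_s$ and $w_s$ determine each other up to $O(1)$ choices, for every $s$. Applying the definition of $P_L$ to $(V,f(V)_{\alpha(i+L)})$ conditioned on $S$, we obtain
$$
(1-\beta)H(w_{i+L}|w_i,S)+\beta H(w_{i+L}|w_i,u,Z)\le P_L+O(1).
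$$
Summing gives $(1-\beta)H(w|S)+\beta H(w|u,Z)\le Pn+o(n)$. Since $\beta<1$, comparison with \eqref{eq:u} shows that $\cI(w;u|S)=o(n)$.

By conditional independence, $\cI(w;u'|u)$ and $\cI(w;u'|u,Z)$ are both at most $H(u'|S)-H(u'|S,w)=o(n)$. Hence
\begin{equation}\label{eq:U}
(1-\beta)H(w|U)+\beta H(w|U,Z)\ge Pn-o(n),
\end{equation}
and by symmetry the same holds with $Z'$ in place of $Z$.

\emph{Step 2: comparison of the two heights.} Put $Y=f(x)$, $Y'=f(x')$ and $D=Y'-Y=\Delta_tf(x)$. Write $\bar Y=Y_{\alpha(j+n)}$, and define $\bar Y'$ and $\bar D$ likewise. The variable $\bar Y$ is a function of $(u,w)$, and $Z$ determines it up to $O(1)$ choices. So \eqref{eq:U} gives
\begin{equation}\label{eq:Y}
H(w|U)-\beta H(\bar Y|U)\ge Pn-o(n),
\end{equation}
and the same holds for $\bar Y'$.

Given $U$, the variables $w_i$, $x_i$, $x_i'$ determine one another up to $O(1)$ choices. In the same sense they determine $Y_{\alpha i}$ and, by \eqref{eq:close}, $D_{\alpha(i+L)}$. Therefore
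$$
\Sigma:=\sum_iH(Y_{\alpha(i+L)}|w_i,U)
$$
changes by $o(n)$ when $Y$ is replaced by $Y'$. Summing \eqref{eq:basic} over the blocks gives $H(w|U)-\beta\Sigma\le Pn+o(n)$. Together with \eqref{eq:Y}, this yields the first of the inequalities
\begin{align*}
\max\{H(\bar Y|U),H(\bar Y'|U)\}&\le\Sigma+o(n)\\
&\le\sum_iH(Y_{\alpha(i+L)}|Y_{\alpha i},D_{\alpha(i+L)},U)+o(n)\\
&\le\sum_iH(Y_{\alpha(i+L)}|Y_{\alpha i},U)+o(n)\le H(\bar Y|U)+o(n).
\end{align*}
It follows that $H(\bar Y'|U)\le H(\bar Y|U)+o(n)$ and
\begin{equation}\label{eq:indep}
\sum_i\cI(Y_{\alpha(i+L)};D_{\alpha(i+L)}|Y_{\alpha i},U)=o(n).
\end{equation}

Write $V^{[r]}=2^{-r}\lfloor2^rV\rfloor=V_{r\log2}$, and let $\langle\cdot\rangle$ denote the average over the integers $r$ with $\alpha j\le r\log2\le\alpha(j+n)$. For each fixed $\ell$ we have
\begin{gather}
\bigl\langle H(Y'^{[r+\ell]}|Y'^{[r]},U)\bigr\rangle\le\bigl\langle H(Y^{[r+\ell]}|Y^{[r]},U)\bigr\rangle+o(1),\label{eq:av1}\\
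\bigl\langle\cI(Y^{[r+\ell]};D^{[r+\ell]}|Y^{[r]},U)\bigr\rangle=o(1).\label{eq:av2}
\end{gather}
The first follows from the chain rule. For the second, note that $[r\log2,(r+\ell)\log2]$ lies in some $[\alpha i,\alpha(i+L)]$ for all but $o(n)$ values of $r$. For these $r$, replacing $D^{[r+\ell]}$ by $D_{\alpha(i+L)}$ can only increase the mutual information. By the chain rule, the resulting sum over $r$ is at most $\ell$ times the sum in \eqref{eq:indep}.

\emph{Step 3: the law of $Y$ is rarely uniform.} Let $\gamma=(P-1+\alpha\beta)/2>0$ and fix $0<\eta<\min\{\gamma,1/2\}$. For $m\ge1$, let $q_m$ be the probability, averaged over $r$, that the dyadic interval of length $2^{-r}$ containing $Y$ is $(\eta,m)$-uniform for the law of $Y$ given $U$. Put $s=r\log2/\alpha$ and $l=m\log2/\alpha$, and consider
$$
H(x_{s+l}|x_s)-\beta H(Y^{[r+m]}),
$$
computed conditionally on a value of $(U,Y^{[r]})$. This quantity is at most $P_l$ by \eqref{eq:basic}. If the interval is uniform, it is at most
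$$
l+\log2-\beta(1-\eta)\alpha l\le(P-\gamma)l+\log2.
$$
Since $x_s$ determines $Y^{[r]}$ up to $O(1)$ choices, its mean, averaged over $r$, is at least
$$
\frac ln\bigl(H(w|U)-\beta H(\bar Y|U)\bigr)-O(1)-o(1)\ge Pl-O(1)-o(1).
$$
Thus $\gamma lq_m\le\cE(l)+O(1)+o(1)$, and so
\begin{equation}\label{eq:porous}
\lim_{m\to\infty}\limsup_{n\to\infty}q_m=0.
\end{equation}

\emph{Step 4: one height determines the other.} Fix $m$, take $\sigma$ from Theorem \ref{th:hochman}, and fix a large $\ell$. For each $r$ and each value of $(U,Y^{[r]},D^{[r]})$, let $\lambda$ be the conditional law of
$$
\bigl(2^r(Y-Y^{[r]}),\ 2^r(D-D^{[r]})\bigr),
$$
and let $\nu$ be its second marginal. Let $\mu$ be the law of the first coordinate given only $(U,Y^{[r]})$. Below, $\E$ includes the average over $r$.

On the $4^\ell$ dyadic squares of side $2^{-\ell}$, the mean relative entropy of $\lambda$ with respect to $\mu\times\nu$ is exactly the left side of \eqref{eq:av2}. By Pinsker's inequality, the total variation distance between these two discretized measures tends to zero in mean. Entropy is uniformly continuous on a finite alphabet, and $(Y^{[r]},D^{[r]})$ determines $Y'^{[r]}$ up to two choices. Adding the two coordinates and using \eqref{eq:av1}, we get
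$$
\E H_\ell(\mu*\nu)\le\frac{\langle H(Y'^{[r+\ell]}|Y'^{[r]},U)\rangle}{\ell\log2}+O(1/\ell)+o(1)\le\E H_\ell(\mu)+O(1/\ell)+o(1).
$$
By concavity we always have $H_\ell(\mu*\nu)\ge H_\ell(\mu)-O(1/\ell)$. So the hypothesis of Theorem \ref{th:hochman} holds outside an event of probability $O(1/(\sigma\ell))+o(1)$. As $\E\,\cU(\mu)=q_m+o(1)$, the chain rule and \eqref{eq:hochman} give
$$
\frac{H(\bar D|\bar Y,U)}{\alpha n}\le\E H_\ell(\nu)+o(1)\le2q_m+3\eta+O\Bigl(\frac m\ell+\frac1{\sigma\ell}\Bigr)+o(1).
$$
Let $n\to\infty$, then $\ell\to\infty$, then $m\to\infty$, and finally $\eta\to0$. By \eqref{eq:porous} we obtain $H(\bar D|\bar Y,U)=o(n)$, and hence $H(\bar Y'|U,Z)=o(n)$.

\emph{Step 5: conclusion.} By the definition of $P_n$,
$$
(1-\beta)H(w|u')+\beta H(w|u',\bar Y')\le P_n+O(1).
$$
Compare this with \eqref{eq:u} for the primed variables. As $Z'$ determines $\bar Y'$ up to $O(1)$ choices, we find that $\cI(w;Z'|u',\bar Y')=o(n)$. By conditional independence,
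$$
\cI(w;Z'|U,Z,\bar Y')\le H(Z'|u',\bar Y')-H(Z'|u',w)=\cI(w;Z'|u',\bar Y')=o(n).
$$
With Step 4 this gives $\cI(w;Z'|U,Z)=o(n)$. Now \eqref{eq:goal} follows from \eqref{eq:U}.
\end{proof}

\section{Transcendental bases}\label{sec:trans}

In this section $b$ is transcendental.

\subsection{A Diophantine estimate}

The construction of recurrences in the following proof is the classical one of Thue and Pisot; see \cite{Pisot}.

\begin{lemma}\label{lem:dioph}
There are $c>0$ and infinitely many positive integers $m$ for which no real number $t$ satisfies
$$
b^{cm^2}\le|t|\le b^{3cm^2}\qquad\text{and}\qquad\|b^kt\|\le b^{-m}\quad(0\le k\le m).
$$
\end{lemma}

\begin{proof}
Let $c<1/20$ be small, and suppose that such a $t$ exists for every large $m$. Let $a_k$ be the integer nearest to $b^kt$, so that $|a_k|\le b^{4cm^2}$. For a polynomial $Q=\sum q_kx^k$ of degree at most $m$, put $\Lambda(Q)=\sum q_ka_k$.

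On integer polynomials of degree at most $m/2$ with coefficients in $[0,b^{m/2}]$, the map $\Lambda$ takes at most $b^{5cm^2}$ values. By the pigeonhole principle there are nonzero $Q_1,Q_2\in\Z[x]$ in the kernel of $\Lambda$ such that
\begin{itemize}
\item $Q_1$ has degree at most $10cm$ and coefficients of modulus at most $b^{m/2}$;
\item $Q_2$ has degree at most $m/2$ and coefficients of modulus at most $b^{10cm}$.
\end{itemize}
Since $|a_{k+1}-ba_k|\le(1+b)b^{-m}$, we have $|\Lambda(x^{k+1}Q_i)-b\Lambda(x^kQ_i)|<1$ as long as $x^{k+1}Q_i$ has degree at most $m$. These values of $\Lambda$ are integers. By induction, $\Lambda$ vanishes on all multiples of $Q_1$ or $Q_2$ of degree at most $m$.

Let $Q\in\Z[x]$ be the primitive greatest common divisor of $Q_1$ and $Q_2$. In $\Q[x]$ we can write $Q=V_1Q_1+V_2Q_2$, where both terms have degree at most $\deg Q_1+\deg Q_2\le m$. Hence $\Lambda(Q)=0$. As $Q$ divides $Q_2$ in $\Z[x]$, its Mahler measure is at most that of $Q_2$. Its coefficients therefore satisfy
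$$
\sum|q_k|\le2^{\deg Q}\,m\,b^{10cm}\le e^{Ccm},
$$
where $C\ge10$ depends only on $b$. If $c$ is small, then $|tQ(b)|\le e^{Ccm}b^{-m}\le1$, and so $|Q(b)|\le b^{-cm^2}$.

Put $N=\lceil Ccm\rceil$. For small $c$, this takes every large integer value, and $b^{-cm^2}\le e^{-C_0N^2}$. By Theorem \ref{th:gelfond}, $b$ is algebraic, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:level} for transcendental $b$}

We use large integers $R$, $\Gamma$, $M$ and a small $\delta>0$, chosen in this order. Let $\eps$ be given by Proposition \ref{prop:double}. Finally, let $m$ be a large integer from Lemma \ref{lem:dioph}, and put $n=(\lceil2/\alpha\rceil+2)m$.

\emph{Step 1: a profile.} Put $G=2\Gamma+2$ and $B=GM^4$. For $k\in\Z$, let $\rho\in[0,M^2)$ be its residue modulo $M^2$. Define $\psi:\Z\to\Z$ by $\psi(0)=0$ and
$$
\psi(k+1)-\psi(k)=\begin{cases}0,&\rho=0,\\B+G\rho,&\rho\ne0.\end{cases}
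$$
Call $k$ \emph{regular} if $1\le\rho\le M^2-M$. For regular $k$, put $p=B+G\rho-\Gamma-1\le2B$. Then
\begin{equation}\label{eq:profile}
\begin{aligned}
\psi(k+l)-\psi(k)&\ge(p+1+\Gamma)\,l&&(1\le l\le M),\\
\psi(k)-\psi(k-l)&\le(p-1-\Gamma)\,l&&(l\ge1).
\end{aligned}
\end{equation}
The first inequality is clear, and so is the second for $l\le\rho$, since $p-1-\Gamma=B+G(\rho-1)$. Suppose that $l>\rho$. The last $\rho$ increments include a zero, so their sum is at most $(\rho-1)(p-1-\Gamma)$. The other $l-\rho$ increments have sum at most $B(l-\rho+1)$. Indeed, the sum over a full period is at most $BM^2$, and the sum over part of a period exceeds $B$ times its length by at most $GM^4=B$. This proves \eqref{eq:profile}.

\emph{Step 2: the labels.} Take a pair which is extremal, with a very small error, on a very long interval. By Lemma \ref{lem:local}(b) and \eqref{eq:P}, there is an integer $j$ such that this pair $(X,Z)$ is $\eps$-extremal on $[j,j+n]$ and
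\begin{equation}\label{eq:past}
H(X_{i'}|X_i)\ge(1-\alpha)(i'-i),\qquad i:=j-\lfloor2cm^2\rfloor\ge0,\quad i':=i+\lfloor cm^2/2\rfloor.
\end{equation}
Let $u$ and $w$ be as in Subsection \ref{subsec:double}. For $v\in\{0,R,2R,\dots\}$ and $k\in\Z$ put
$$
\varphi_v(k):=\min\{\psi(k)-v,\ \alpha(n-k)/2\}.
$$
Let $S_v$ record, for each $0\le k\le n$, the interval of $\cD_{\max\{\varphi_v(k),0\}}$ which contains the fractional part of $b^{j+k}u$. Then $S_{v-R}$ determines $S_v$, and $S_v$ is constant for $v\ge2Bn$. Let $S_*$ record the same fractional parts, rounded down to multiples of $\eps$. Each $(S_v,S_*)$ is an $\eps$-label, and $H(S_*,w)=O_\eps(n)$.

Suppose that two values $u_1,u_2$ of $u$ occur with the same value of $(X_i,S_0)$. Since $\varphi_0(k)\ge m$ for $m\le k\le2m$, the number $t_0=b^{j+m}(u_1-u_2)$ satisfies $\|b^kt_0\|\le b^{-m}$ for $0\le k\le m$. Also $|t_0|\le2b^{j+m-i}\le b^{3cm^2}$. Lemma \ref{lem:dioph} gives $|t_0|<b^{cm^2}$, so $|u_1-u_2|\le b^{-i'}$. Thus $(X_i,S_0)$ determines $X_{i'}$ up to $O(1)$ choices. By \eqref{eq:past},
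$$
H(S_0|S_*,w)\ge c_1n^2,
$$
where $c_1>0$ depends only on $b$ and $\alpha$. By the chain rule there is $v\ge R$ with
\begin{equation}\label{eq:increment}
H(S_{v-R}|S_v,S_*,w)\ge\frac{c_1Rn}{3B}.
\end{equation}
We fix this $v$ and double the pair using the label $S=(S_v,S_*)$. The resulting translation satisfies
\begin{equation}\label{eq:upper}
\|b^{j+k}t\|\le b^{-\varphi_v(k)}\qquad\text{for all }k\in\Z.
\end{equation}
For $k\notin[0,n]$ this is trivial, because $\varphi_v(k)\le0$.

\emph{Step 3: the bound \eqref{eq:upper} is often nearly attained.} Call $k\in[0,n]$ \emph{active} if $-R<\psi(k)-v<\alpha(n-k)/2$. Only the active coordinates of $S_{v-R}$ and $S_v$ can differ. Since $\psi(k+l)-\psi(k)\ge B(l-1)/2$, the active indices form an interval of at most $2n/B$ integers. Call an active $k$ \emph{visible} if
\begin{equation}\label{eq:visible}
\|b^{j+k}t\|\ge b^{-\psi(k)+v-R}.
\end{equation}
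Given $S_v$, the $k$th coordinate of $S_{v-R}$ has at most $2b^R$ possible values. If $k$ is not visible, then $u'$ determines it up to $O(1)$ choices. By conditional independence,
$$
H(S_{v-R}|S,w)=H(S_{v-R}|S,w,u')\le\sum_{k\text{ active}}\bigl(O(1)+R\,\Prob(k\text{ is visible})\bigr).
$$
If $R$ is large, \eqref{eq:increment} shows that the expected number of visible indices is at least $c_1n/(4B)$. So with probability at least $c_1/16$ there are at least $c_1n/(8B)$ of them. Taking $\delta<c_1/16$, we can fix a value of $U$ for which this happens and the doubled pair is $\delta$-extremal on $[j,j+n]$.

\emph{Step 4: visible indices give thinness.} Let $k$ be visible and regular, with $k+M$ active. Let $g=\Delta_tf$, with coefficients as in \eqref{eq:coeff}. For $l\le M$ we have $\varphi_v(k+l)=\psi(k+l)-v$. Hence \eqref{eq:upper}, \eqref{eq:visible} and \eqref{eq:profile} give
$$
|g_{j+k+l}|\,b^{ql}\lesssim b^{R-\Gamma|l|}\,|g_{j+k}|\qquad(-j-k\le l\le M,\ q=p,p+1).
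$$
Next, $\varphi_v(k+M+l)\ge\varphi_v(k+M)-\alpha l/2$ for $l\ge0$, and $\varphi_v(k+M)\le\alpha(n-k-M)$. So \eqref{eq:oscdiff} and \eqref{eq:upper} show that every fiber $\widetilde F$ of the doubled pair satisfies
$$
\osc(g,\widetilde F)+\sum_{l>M}|g_{j+k+l}|\lesssim b^{-\alpha(j+k+M)-\varphi_v(k+M)}\lesssim b^{R-(p+1+\Gamma)M}\,|g_{j+k}|.
$$
If $\Gamma$ is large in terms of $R$, Lemma \ref{lem:gap} applies at the index $j+k$, with $k_1=j+k+M$ and $L=M$. Since $p\le2GM^4$, the doubled pair is thin on $[j+k,j+k+M]$ once $M$ is large.

Among the active $k$, at most $2n/(BM)+2M$ are irregular or have $k+M$ inactive. By \eqref{eq:thin} and Lemma \ref{lem:local}(b), applied to the interval of active indices shifted by $j$,
$$
\frac{c_1n}{8B}-\frac{2n}{BM}-2M\le\frac1\omega\Bigl(\delta n+2\cE(n)+\frac{2n}B\,\frac{\cE(M)}M\Bigr).
$$
This is false if $M$ is large, $\delta$ is small compared with $1/B$, and $m$ is large. The contradiction proves Theorem \ref{th:level} for transcendental $b$. \qed

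\section{Algebraic bases}\label{sec:alg}

Now let $b$ be algebraic, with minimal polynomial $\sum_{l=0}^dq_lx^l\in\Z[x]$ and conjugates $b_1,\dots,b_d$. Choose $\kappa\in(0,1/2]$ so that each $|b_i|$ is equal to $1$, at most $b^{-2\kappa}$, or at least $b^{2\kappa}$.

A \emph{solution} is a real sequence $(\xi_k)$, defined on an interval of at least $d$ integers, which satisfies $\sum_lq_l\xi_{k+l}=0$. It has the form $\xi_k=\sum_i\gamma_ib_i^k$, and the invertibility of the Vandermonde matrix gives
\begin{equation}\label{eq:vandermonde}
\max_i|\gamma_ib_i^k|\asymp\max_{0\le l<d}|\xi_{k+l}|.
\end{equation}
Put $\eps_0=(4b\sum|q_l|)^{-1}$. If $\xi_k\equiv b^kt\pmod1$ and $|\xi_k|\le\eps_0$ on an interval, then $\xi$ is a solution there, because $\sum_lq_l\xi_{k+l}$ is an integer of modulus less than $1$.

\subsection{Smoothing translations}

\begin{definition}
Given $C_1$, $M$ and $\zeta>0$, we say that $t\in\R$ is \emph{smoothing at} $k\in\Z$ if $\tau:=\|b^kt\|>0$ and
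\begin{equation}\label{eq:smoothing}
\|b^{k+l}t\|\le\begin{cases}\tau\,b^{C_1|l|},&l<0,\\\tau\,b^{-\kappa l},&0\le l\le M,\\\tau\,b^{-\kappa M+\zeta l},&l>M.\end{cases}
\end{equation}
\end{definition}

\begin{proposition}\label{prop:alg}
There are integers $C_1,D_0\ge1$, depending only on $b,\alpha,A$, with the following property. Let $M,\zeta>0$, let $K$ be an integer which is sufficiently large in terms of $\zeta$, and let $\delta,m_0>0$. Then there are $\delta'>0$ and $N_0$ such that, whenever $(X,Z)$ is $\delta'$-extremal on an interval $I$ of length at least $N_0$, we can find integers $m\ge m_0$ and $j$ with $[j,j+n]\subset I$, where $n=Km$, a real number $t$, and a new pair such that:
\begin{itemize}
\item[(a)] the new pair is $\delta$-extremal on $[j+m,j+2m]$;
\item[(b)] each of its fibers satisfies \eqref{eq:fibers} and meets at least $b^{(1-\alpha)m/4}$ intervals of $\cD_{j+m}$;
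\item[(c)] for each integer $k\in[j+m,j+2m]$ there is $k'\in[k,k+D_0]$ such that $t$ is smoothing at $k'$ and $\|b^{k'}t\|\ge b^{-C_1m}$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose a small $\delta_1$ with $2K\delta_1<\min\{\delta,\omega\}$, and let $\eps\le\eps_0/2$ be given by Proposition \ref{prop:double} for $\delta_1$. Then take $m$ large, and finally take $\delta'$ small and $N_0$ large.

\emph{Step 1: the labels.} For an integer $j\ge0$, define a norm on sequences and a pseudometric on $\R$ by
$$
|\xi|_j:=\max_{j\le k\le j+n}|\xi_k|\,b^{\kappa\min\{k-j,\,j+n-k\}},\qquad d_j(y,y'):=\bigl|(\|b^k(y-y')\|)_k\bigr|_j.
$$
Take a maximal set of points at mutual $d_j$-distances greater than $\eps/2$. Its cardinality is $O_{\eps,n}(1)$. For $y\in\R$, let $S_j(y)$ be one of these points within distance $\eps/2$ of $y$.

Say that $y,y'$ are \emph{$j$-close} if $(b^k(y-y'))_{j\le k\le j+n}$ is congruent modulo $1$ to a solution $\xi$ with $|\xi|_j=O(1)$. This relation is invariant under translations, and it is transitive at the cost of adding the constants. It holds if $d_j(y,y')\le\eps_0$, and also if $|y-y'|\le b^{-j-n}$. We need two facts.
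\begin{itemize}
\item[(F1)] On the points which are $j$-close to a given point, $S_j$ takes $O_\eps(1)$ values.
\item[(F2)] If $d_j(y,y')\le\eps_0$ and $\|b^k(y-y')\|\le\eps_0$ for $j-m\le k<j$, then $y$ and $y'$ are $(j-m)$-close.
\end{itemize}
In (F1), the values of $S_j$ are themselves $j$-close to the given point. The corresponding solutions form a bounded $\eps/2$-separated set in a normed space of dimension $d$, which gives the bound.

For (F2), note that by \eqref{eq:vandermonde} a solution with $|\xi|_j\le1$ satisfies
\begin{equation}\label{eq:modes}
|\gamma_ib_i^{j+n}|\lesssim1\ \text{ if }|b_i|>1,\qquad|\gamma_i|\lesssim b^{-\kappa n/2}\ \text{ if }|b_i|=1.
\end{equation}
In the situation of (F2) we have such a solution on all of $[j-m,j+n]$, bounded by $\eps_0$. So we also have $|\gamma_ib_i^{j-m}|\lesssim1$ if $|b_i|<1$. These three estimates give $|\xi|_{j-m}\lesssim1$.

\emph{Step 2: the label does not determine the earlier phases.} Let $\mathcal J$ be the set of integers $j$ with $[j-m,j+n]\subset I$. For $j\in\mathcal J$, double $(X,Z)$ on $[j,j+n]$ using the $\eps$-label $S=S_j(u)$. Let $p_j$ be the probability that
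\begin{equation}\label{eq:event}
\|b^kt\|>\eps_0\quad\text{for some integer }k\in[j-m,j).
\end{equation}
We always have $d_j(x,x')\le\eps$. If \eqref{eq:event} fails, then $x'$ determines $S_{j-m}(x)$ up to $O_\eps(1)$ choices, by (F1) and (F2). In any case it does so up to $O_\eps(\lceil1/\eps_0\rceil^m)$ choices, as we see by first specifying each $b^kx$ modulo $1$, $j-m\le k<j$, to within $\eps_0$. Hence
\begin{align*}
p_j\,m\log\lceil1/\eps_0\rceil+O_\eps(1)&\ge H(S_{j-m}(x)|S,w,x')=H(S_{j-m}(x)|S,w)\\
&\ge H(S_{j-m}(X)|S_j(X))-O_\eps(1).
\end{align*}
The last inequality uses the independence of $w$ and $X$, and two consequences of (F1): up to $O_\eps(1)$ choices, $(S_j(X),w)$ determines $S$, and $S_{j-m}(x)$ determines $S_{j-m}(X)$.

Abbreviate $T_j=S_j(X)$. Then
\begin{equation}\label{eq:telescope}
H(T_{j-m}|T_j)=H(T_j|T_{j-m})+H(T_{j-m})-H(T_j).
\end{equation}
By (F1), $X_{j+n-m}$ determines $T_{j-m}$ up to $O_\eps(1)$ choices. Moreover, $(X_{j+n-m},T_j)$ determines $X_{j+n}$ up to $O(1)$ choices. Indeed, if $S_j(y)=S_j(y')$ and $b^{j+n-m}|y-y'|\le1/2$, then $b^k|y-y'|\le\eps$ for $j+n-m\le k\le j+n$ by induction, since $b\eps\le1/2$. Therefore
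$$
H(T_j|T_{j-m})\ge H(T_j|X_{j+n-m})-O_\eps(1)\ge H(X_{j+n}|X_{j+n-m})-O_\eps(1).
$$
By Lemma \ref{lem:local}(b) and \eqref{eq:P}, the last entropy is at least $(1-\alpha)m$ for at least half of all $j\in\mathcal J$. When we average \eqref{eq:telescope} over $\mathcal J$, its last two terms telescope and contribute $O_{\eps,n}(1/\#\mathcal J)$. So the average of $p_j$ is at least $2c_2$, where $c_2>0$ depends only on $b$ and $\alpha$.

It follows that $p_j\ge c_2$ for a proportion at least $c_2$ of all $j\in\mathcal J$. By Lemma \ref{lem:local}(b), $(X,Z)$ is $\eps$-extremal on $[j,j+n]$ for one of these $j$. We may assume that $\delta_1<c_2$. Proposition \ref{prop:double} then gives a value of $U$ for which \eqref{eq:event} holds and the doubled pair is $\delta_1$-extremal on $[j,j+n]$. This fixes $j$ and $t$.

\emph{Step 3: removing small fibers.} Call a fiber of the doubled pair small if it meets fewer than $b^{(1-\alpha)m/4}$ intervals of $\cD_{j+m}$. Conditioning on whether the fiber is small lowers the mean of $\Psi_{j,j+n}$ by at most $\log2$. Conditioned on small fibers, the pair is thin on $[j,j+m]$, so \eqref{eq:thin} gives
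$$
\Psi_{j,j+n}\le Pn-\omega m+\cE(n)<(P-\delta_1)n-\log2.
$$
Hence the other fibers have positive probability, and the pair conditioned on them has $\Psi_{j,j+n}\ge(P-\delta_1)n-\log2$. This is our new pair. It satisfies (b), and it satisfies (a) by Lemma \ref{lem:local}(a).

\emph{Step 4: the contracting part of $t$ is not negligible.} Let $j_1$ be the largest $k$ in \eqref{eq:event}. For $j_1<k\le j+n$, let $\xi_k\in[-\eps_0,\eps_0]$ be congruent to $b^kt$. This is a solution with $|\xi|_j\le1$. Put $\rho_k=\max\{|\gamma_ib_i^k|:|b_i|<1\}$, with $\rho_k=0$ if there is no such conjugate. For some $C=C(b)$ we have
\begin{equation}\label{eq:rho}
b^{-Cl}\rho_k\le\rho_{k+l}\le b^{-2\kappa l}\rho_k\qquad(l\ge0),
\end{equation}
and \eqref{eq:modes} gives
\begin{equation}\label{eq:xi}
|\xi_k|\lesssim\rho_k+b^{-\kappa n/2}\qquad(j_1<k\le j+n/2).
\end{equation}

Let $g=\Delta_tf$. Since $|g_{j_1}|\gtrsim b^{-\alpha j_1}$, condition \eqref{eq:gap1} holds with $k=k_1=j_1$ and some $p=O(1)$. Suppose that $\rho_{j_1}\le b^{-(2p+3)m}$. By \eqref{eq:oscdiff} and \eqref{eq:xi}, each fiber $\widetilde F$ satisfies
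$$
\osc(g,\widetilde F)+\sum_{i>j_1}|g_i|\lesssim b^{-\alpha j_1}\bigl(b^{-(2p+3)m}+b^{-\kappa n/2}+b^{-\alpha n/2}\bigr).
$$
For large $K$ and $m$ this gives \eqref{eq:gap2} with $L=2m$. By Lemma \ref{lem:gap}, $\widetilde F$ meets $O(1)$ intervals of $\cD_{j_1+2m}$. As $j_1+2m\ge j+m$, this contradicts (b).

So $\rho_{j_1}>b^{-(2p+3)m}$, and \eqref{eq:rho} gives $\rho_{j+4m}\ge b^{-C_2m}$ with $C_2=O(1)$. For large $K$, \eqref{eq:xi} becomes
\begin{equation}\label{eq:xi2}
|\xi_k|\lesssim\rho_{\min\{k,\,j+4m\}}\qquad(j_1<k\le j+n/2).
\end{equation}

\emph{Step 5: proof of} (c). Given $k\in[j+m,j+2m]$, choose $k'\in[k,j+4m]$ to maximize $|\xi_{k'}|b^{\kappa k'}$, and put $\tau=|\xi_{k'}|$. By \eqref{eq:vandermonde}, \eqref{eq:rho} and \eqref{eq:xi2},
$$
\rho_k\lesssim\tau\,b^{\kappa(k'-k)}\lesssim\rho_k\,b^{-\kappa(k'-k)}.
$$
Hence $k'-k\le D_0$ for some $D_0=O(1)$, and $\tau\asymp\rho_k\ge b^{-C_2m}$. We check \eqref{eq:smoothing} according to the position of $k'+l$.
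\begin{itemize}
\item If $k'+l\le j_1$, then $|l|\ge m$, so $1\lesssim\tau b^{C_2|l|}$. If $j_1<k'+l<k'$, then $|\xi_{k'+l}|\lesssim\tau b^{C|l|}$. Both cases are covered by a large $C_1=O(1)$, which we also take so that $\tau\ge b^{-C_1m}$.
\item If $k'\le k'+l\le j+4m$, then $|\xi_{k'+l}|\le\tau b^{-\kappa l}$ by the choice of $k'$. For large $m$ this range includes $0\le l\le M$.
\item If $j+4m<k'+l\le j+n/2$, then $|\xi_{k'+l}|\lesssim\tau b^{-4\kappa m}$, which suffices for large $m$.
\item If $k'+l>j+n/2$, then $l\ge(K/2-3)m$. So $\tau b^{-\kappa M+\zeta l}\ge1$, provided that $\zeta(K/2-3)\ge C_2+1$ and $m$ is large. \qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{th:level} for algebraic $b$}

Let $M$ be a large integer. Put $r=2M(D_0+1)$ and $\zeta=\alpha/(2r)$, and write $\tau_k(t)=\max_{0\le l\le D_0}\|b^{k+l}t\|$. If $t$ is smoothing at some $k'\in[k,k+D_0]$, then
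\begin{equation}\label{eq:tau}
\tau_k(t)\asymp\|b^{k'}t\|,\qquad\|b^{k+l}t\|\lesssim\tau_k(t)\,b^{\zeta l},\qquad\|b^{k-l}t\|\lesssim\tau_k(t)\,b^{C_1l}
\end{equation}
for $l\ge0$, with constants independent of $M$. Given $t_1,\dots,t_s$ and $T\subset\{1,\dots,s\}$, put
$$
\Delta_T:=\prod_{i\in T}\Delta_{t_i},\qquad\lambda_k(T):=b^{-\alpha k}\prod_{i\in T}\tau_k(t_i).
$$

\begin{claim}\label{claim}
Let $0\le s\le r$ and $\delta>0$. There are intervals $I$ of arbitrarily large length $N$, with a $\delta$-extremal pair on $I$ and numbers $t_1,\dots,t_s$, such that for every integer $k\in I$:
\begin{itemize}
\item[(i)] each $t_i$ is smoothing at some point of $[k,k+D_0]$;
\item[(ii)] $\osc(\Delta_Tf,F)\le b^{-N}\lambda_k(T)$ for every $T\subset\{1,\dots,s\}$ and every fiber $F$.
\end{itemize}
\end{claim}

\begin{proof}
For $s=0$, take a pair which is extremal, with a small error, on an interval of length $(1+1/\alpha)N$. Let $I$ be the initial part of length $N$, and use Lemma \ref{lem:local}(a).

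Assume the claim for some $s<r$. Let $K$ be large in terms of $r$, and apply Proposition \ref{prop:alg} to a pair given by the claim with error $\delta'$ and length $N\ge N_0$. We take the new pair, the interval $[j+m,j+2m]$, and $t_{s+1}=t$. Only (ii) needs proof.

Fix $T\subset\{1,\dots,s\}$, and put $g=\Delta_Tf$ and $\lambda=\lambda_j(T)$. By \eqref{eq:tau} and Proposition \ref{prop:alg}(c), there is $C_3=O_r(1)$ such that
\begin{equation}\label{eq:lambda}
\min\{\lambda_k(T),\lambda_k(T\cup\{s+1\})\}\ge\lambda\,b^{-C_3m}\qquad(j+m\le k\le j+2m).
\end{equation}
Since $N\ge n$, the oscillation of $g$ on each old fiber is at most $\lambda b^{-n}$. The same then holds on a new fiber $\widetilde F$. We must estimate the oscillation on $\widetilde F+t$, which is only close to an old fiber $F'$.

By \eqref{eq:tau}, the coefficients of $g$ satisfy $|g_{j-l}|\lesssim_r\lambda b^{(C_1r+1)l}$ and $|g_{j+l}|\lesssim_r\lambda b^{-\alpha l/2}$ for $l\ge0$. Write $g(b^{-j}v)=G_0(v)+G_1(v)$, where $G_0$ consists of the terms of index at most $j$. Then $G_1$ has supremum norm and $\alpha/2$-H\"older constant $O_r(\lambda)$, and $|G_0^{(p)}|\lesssim_r\lambda$ for $p=C_1r+2$.

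Let $J$ be an interval of length $3$ containing the $b^{-n}$-neighborhood of $b^j(\widetilde F+t)$. By Proposition \ref{prop:alg}(b), for large $m$ the set $J\cap b^jF'$ contains $p$ points at mutual distances at least $b^{-m}$. At these points $G_0$ is within $O_r(\lambda)$ of a constant, and so is its Taylor polynomial of degree $p-1$ at the center of $J$. Lagrange interpolation gives $|G_0'|\lesssim_r\lambda b^{pm}$ on $J$. Consequently,
$$
\osc(g,\widetilde F+t)\lesssim_r\lambda\bigl(b^{pm-n}+b^{-\alpha n/2}\bigr).
$$
If $K$ and $m$ are large, both $g$ and $\Delta_tg$ therefore oscillate by at most $\lambda b^{-(C_3+1)m}$ on $\widetilde F$. By \eqref{eq:lambda} this proves (ii), with $m$ in place of $N$.
\end{proof}

Apply Claim \ref{claim} with $s=r$, with $\delta$ small and with $N\ge M^2$ large. Fix an integer $k\in I$. By the choice of $r$, some $2M$ of the $t_i$ are smoothing at the same $k'\in[k,k+D_0]$. Denote them by $t_l^\sigma$, where $1\le l\le M$ and $\sigma=\pm1$. Put $\tau_l^\sigma=\|b^{k'}t_l^\sigma\|$ and $\lambda=b^{-\alpha k'}\prod_{l,\sigma}\tau_l^\sigma$, and consider
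$$
h:=\prod_{l,\sigma}\Bigl(\Delta_{t_l^\sigma}+1-e(\sigma b^{k'+l}t_l^\sigma)\Bigr)f.
$$
Below, $C$ denotes constants independent of $M$. Expanding the product and using Claim \ref{claim}(ii), we get $\osc(h,F)\le C^M\lambda b^{-N}$ for every fiber $F$.

The factor indexed by $(l,\sigma)$ multiplies $e(\pm b^{k'+i}x)$ by
$$
e(\pm b^{k'+i}t_l^\sigma)-e(\sigma b^{k'+l}t_l^\sigma).
$$
This vanishes when $i=l$ and the sign is $\sigma$. By \eqref{eq:smoothing}, its modulus is
\begin{itemize}
\item at least $4(1-b^{-\kappa})\tau_l^\sigma$ when $i=0$;
\item at most $4\pi\tau_l^\sigma b^{C_1|i|}$ when $i<0$;
\item at most $4\pi\tau_l^\sigma b^{-\kappa l+\zeta i}$ when $i>M$.
\end{itemize}
Let $h_i^\pm$ be the coefficient of $e(\pm b^ix)$ in $h$. Then $\re h$ and $\im h$ are series as in Lemma \ref{lem:gap}, with coefficients of modulus $|h_i^++\overline{h_i^-}|$ and $|h_i^+-\overline{h_i^-}|$. Since $2M\zeta\le\alpha/2$, one of these two functions, say $g$, satisfies
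\begin{gather*}
|g_{k'}|\ge C^{-M}\lambda,\qquad|g_{k'-i}|\le C^M\lambda\,b^{(2C_1M+1)i}\quad(1\le i\le k'),\\
g_{k'+1}=\dots=g_{k'+M}=0,\qquad\sum_{i>M}|g_{k'+i}|\le C^M\lambda\,b^{-\kappa M^2}.
\end{gather*}
So \eqref{eq:gap1} holds at the index $k'$, with $k_1=k'+M$ and some $p\asymp M$ independent of $k$. For large $M$, \eqref{eq:gap2} holds for every fiber, with $L=\lfloor\kappa M^2/(2p+2)\rfloor\asymp M$. By Lemma \ref{lem:gap}, inside each interval of $\cD_k$ every fiber meets $O(M)$ intervals of $\cD_{k+L}$.

Thus, if $M$ is large, the pair is thin on $[k,k+L]$ for every integer $k\in I$. By \eqref{eq:thin} and Lemma \ref{lem:local}(b),
$$
N-L-1\le\omega^{-1}\bigl(\delta N+2\cE(N)+N\cE(L)/L\bigr).
$$
This is false if $M$ is large, $\delta$ is small and $N$ is large. The proof of Theorem \ref{th:level} is complete. \qed

\section{Dimensions of Weierstrass graphs}\label{sec:graphs}

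\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) Let $0<r<R\le1$. Divide a square of side $R$, with sides parallel to the axes, into $O(R/r)$ horizontal strips of height at most $r$. Since $r\le r^\alpha$, Theorem \ref{th:level} shows that the part of the graph in each strip is covered by $C(R/r)^{1-\alpha+\eps}$ squares of side $r$. So the Assouad dimension is at most $2-\alpha$.

Now lift Lebesgue measure on $I$ to the graph. By \eqref{eq:level} with $r=R^{1/\alpha}$, a square of side $R$ has measure at most
$$
Cr(R/r)^{1-\alpha+\eps}\le CR^{2-\alpha-\eps/\alpha}.
$$
The mass distribution principle shows that the Hausdorff dimension is at least $2-\alpha$, and \eqref{eq:chain} gives the result.

(ii) Let $g$ be $\gamma$-H\"older with $\alpha<\gamma\le1$, and let $F=\{x\in I:f(x)=g(x)\}$. If $|J|^{\gamma/\alpha}\le r\le|J|\le1$, then the oscillation of $g$ on $J\cap I$ is at most a constant times $r^\alpha$. By Theorem \ref{th:level},
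$$
N(F\cap J,r)\le C(|J|/r)^{1-\alpha+\eps}.
$$
For arbitrary $r<R\le1/2$, apply this successively along the scales $R$, $R^{\gamma/\alpha}$, $R^{(\gamma/\alpha)^2},\dots$ until $r$ is reached. As $\log r/\log R\le1+\log_2(R/r)$, the number of steps is at most a constant times $\ln\ln(4R/r)$. The accumulated constant is therefore at most $C'(R/r)^\eps$. Hence $\dim_AF\le1-\alpha+2\eps$ for every $\eps>0$.

(iii) Apply \eqref{eq:level} to intervals of length $1$, with $r^{1/\alpha}$ and $\alpha\eps$ in place of $r$ and $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We have $W_{a,b}(x)=f(x/2\pi)$, where $f$ is given by \eqref{eq:f} with $c_k=a^k$ and $\alpha=-\log_ba\in(0,1)$. All the dimensions involved are bi-Lipschitz invariant. The theorem follows from Corollary \ref{cor:main}(i) and \eqref{eq:chain}.
\end{proof}

\begin{remark}
We do not address the part of Fraser's question which concerns Takagi functions. The smoothness of the cosine is essential in Lemma \ref{lem:gap}, and by \cite{Yu} the formula in Theorem \ref{th:main} fails for some Takagi functions.
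\end{remark}

Our proof gives no information on how the constant in \eqref{eq:level} depends on $\eps$.

\begin{question}
Does \eqref{eq:level} hold with $\eps=0$ for every real $b>1$?
\end{question}

\end{document}
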